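\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\texttt{Step~#1.}}

\title[Controllability of the variable density Euler equations]{Global exact boundary controllability of the incompressible Euler equations with variable density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

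\begin{abstract}
We study the density-dependent incompressible Euler equations in a smooth bounded domain of dimension two or three. We show that boundary controls drive any smooth state with positive density to any other, in an arbitrarily short time and without loss of smoothness. There is no restriction on the variation of the density, which, unlike the velocity, cannot be made small by scaling. The controls can be confined to any open part of the boundary that meets each of its components, provided that, near the remaining part, the two densities are constant and the two velocities are tangential. The density variations are removed piece by piece, following a strategy of Kukavica and O\.za\'nski for ideal MHD. To transport the pieces, we prove that a localized force can approximately realize prescribed volume-preserving rearrangements of the fluid. This reduces, through Lie brackets, to a linearized Calder\'on problem.
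\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Let $\Omega\subset\R^n$, where $n\in\{2,3\}$, be a bounded, connected, smooth domain with outward unit normal $\nn$. Let $\Gamma\subset\p\Omega$ be open, and let $g\in\R^n$ be the gravity vector, possibly zero. An ideal incompressible fluid of variable density, which can enter and leave $\Omega$ only through $\Gamma$, obeys
\begin{equation}\label{euler}
\begin{split}
\p_t\rho+u\cdot\nabla\rho&=0,\\
\rho(\p_tu+u\cdot\nabla u)+\nabla p&=\rho g,\\
\dv u&=0\quad\text{ in }\Omega,\\
u\cdot\nn&=0\quad\text{ on }\p\Omega\setminus\Gamma .
\end{split}
\end{equation}
The problem of global exact controllability asks whether two given states $(\rho_0,u_0)$ and $(\rho_1,u_1)$ can be joined by a solution of \eqref{euler} in a given time $T>0$. The controls are the values of $u\cdot\nn$ on $\Gamma$ and the values of $(\rho,u)$ at the points where $u\cdot\nn<0$. Together with the initial state they determine a smooth solution uniquely, as the energy estimate for $\int(\rho|u-u'|^2+|\rho-\rho'|^2)$ shows.

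For constant density this question, which goes back to J.-L.~Lions \cite{L}, was answered by Coron \cite{C} in two dimensions and by Glass \cite{G1} in three. Their return method was extended to the inviscid Boussinesq system by Fern\'andez-Cara, Santos and Souza \cite{FSS}, and to ideal MHD in \cite{RW,KNV,R,KO}. Much less is known when the density varies. The problem was discussed for viscous fluids by Fern\'andez-Cara \cite{F}. The closest result is due to Badra, Ervedoza and Guerrero \cite{BEG}. It is also for viscous fluids, and it is local: the initial state has to be near a given smooth trajectory, which is assumed to carry every particle out of the domain. We know of no earlier controllability result for \eqref{euler} with nonconstant density.

Three features separate \eqref{euler} from the inviscid models above. (1) The scaling $(\rho,u)(t)\mapsto(\rho,\varepsilon u)(\varepsilon t)$ leaves the size of $\rho$ unchanged, whereas the analogous scaling makes a temperature or a magnetic field small. (2) Potential flows, on which the return method is built, are in general not solutions, since a pressure gradient creates vorticity at the rate $\rho^{-2}\nabla\rho\times\nabla p$. (3) There is no global existence theory, even in two dimensions, and an accelerated fluid is subject to the Rayleigh--Taylor instability. It is therefore not clear that there is even one smooth solution which starts from a given density and carries a given particle out of $\Omega$.

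Our starting point is an idea of Kukavica and O\.za\'nski \cite{KO}. To eliminate a magnetic field, they divide the fluid into finitely many pieces. Each piece is carried into an extension of the domain, the field on it is removed there by a surgery, and the piece is brought back. We treat the logarithm of the density in the same way. In \cite{KO} the pieces are carried by perturbations of explicit Euler flows. Because of (1)--(3) no such flows are available here, and most of our work goes into replacing them.

To state the result, we call $(\rho,u)\in C^\infty(\overline\Omega)$ a \emph{state} if $\rho>0$ on $\overline\Omega$ and $\dv u=0$. A state is \emph{admissible} if $\p\Omega\setminus\Gamma$ has a neighbourhood $N$ in $\overline\Omega$ such that $\rho$ equals a single constant on $N$ and $u\cdot\nn=0$ on $N\cap\p\Omega$. If $\Gamma=\p\Omega$, then every state is admissible. By a \emph{solution} we mean a pair $(\rho,u)\in C([0,T];C^\infty(\overline\Omega))$ with $\rho>0$, such that $[0,T]$ splits into finitely many closed intervals, on each of which $(\rho,u)$ is $C^\infty$ and satisfies \eqref{euler} with a smooth pressure.

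\begin{theorem}[Main result: global controllability in 3D and 2D]\label{T01}
Suppose that $\Gamma$ meets every connected component of $\p\Omega$. Let $T>0$, and let $(\rho_0,u_0)$ and $(\rho_1,u_1)$ be admissible states. Then \eqref{euler} has a solution on $[0,T]$ with
\[
(\rho,u)(0)=(\rho_0,u_0),\qquad(\rho,u)(T)=(\rho_1,u_1).
\]
The conclusion persists if $\rho_0$ and $\rho_1$ are replaced by any smooth densities sufficiently close to them in $H^{20}(\Omega)$.
\end{theorem}

For controls on the whole boundary, this solves the problem for all smooth states without vacuum. For example, any stratification at rest can be turned exactly into any other, stable or not. The condition on $\Gamma$ is necessary, because the range of $\rho$ on an uncontrolled component of $\p\Omega$ is conserved. When $\Gamma\ne\p\Omega$, the density is arbitrary away from the uncontrolled wall, but large variations at the wall are not covered. We leave that case open.

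We now describe how the pieces are transported. We enlarge $\Omega$ through $\Gamma$ to a closed container $Q$, and act by forces supported outside $\overline\Omega$. On a sufficiently fast time scale any given velocity is negligible. Hence, as long as we follow only the positions of the particles, we may restart from rest as often as we wish. Away from the force, a fluid that starts from rest first moves in the direction of a Darcy field,
\begin{equation}\label{darcy}
\sigma\nabla p,\qquad\text{where }\ \dv(\sigma\nabla p)=0\ \text{ and }\ \sigma=1/\rho .
\end{equation}
These directions are far from spanning all incompressible motions. We regard them as vector fields on the group of volume-preserving diffeomorphisms, keeping in mind that $\sigma$ moves with the fluid. It turns out that the momentum of the Lie bracket of two such fields is, up to a gradient,
\begin{equation}\label{def_W}
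W(p,p')=\sigma\left(\p_jp\,\nabla\p_jp'-\p_jp'\,\nabla\p_jp\right),
\end{equation}
which in 3D equals $\curl(\sigma\nabla p\times\nabla p')$. Controllability thus becomes a question of completeness of products of solutions to the conductivity equation, as in Calder\'on's inverse problem \cite{Ca}. We answer it with the complex geometrical optics solutions of Sylvester and Uhlmann \cite{SU1,SU2} and, in 2D, of Bukhgeim \cite{Bu}.

To pass from brackets to finite motions, we study normals to the closure of the reachable set, as Bony \cite{Bo} did for the maximum principle. This requires no estimate on the solution beyond a short time, which is how we avoid difficulty (3). The price is that $\sigma$ is only in $H^s$, while the normal is only in $H^{-s}$, so that there is no derivative to spare. We overcome this by first proving that the normal is regular (Section~\ref{sec_cgo}).

The outcome, Lemma~\ref{L_rearr}, is a Lagrangian controllability statement. For homogeneous fluids, Glass and Horsin \cite{GH} showed how to prescribe approximately the motion of a set of particles. Bracket conditions on groups of diffeomorphisms, for fixed families of vector fields, are studied in \cite{AS,AK}.

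The hypothesis at the wall ensures that our Calder\'on problem has full data. Without it one meets a linearized problem with local data. Such problems are treated in \cite{DKSU,BLU} for analytic backgrounds; see also \cite{O} for the nonlinear problem with smooth coefficients. These results do not apply at the regularity just described.

Section~\ref{sec_prelims} collects the tools that we use. Section~\ref{sec_3d} proves Theorem~\ref{T01} for $n=3$ in seven steps. These rely on a well-posedness lemma (Section~\ref{sec_lwp}), the return flows (Section~\ref{sec_return}), and the rearrangement lemma (Sections~\ref{sec_rearr} and~\ref{sec_cgo}). Section~\ref{sec_2d} supplies the one argument that is different for $n=2$.

\section{Preliminaries}\label{sec_prelims}

We fix $s=20$, sum over repeated indices, and always write $\sigma=1/\rho$. The flow of an autonomous vector field $w$ is denoted by $e^{tw}$. For a bounded, connected, smooth domain $Q$ we set
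\[
\HH=\{u\in H^s(Q;\R^n)\colon\dv u=0\text{ in }Q,\ u\cdot\nn=0\text{ on }\p Q\}.
\]
Smooth fields are dense in $\HH$.

Let $\DD$ be the group of orientation-preserving $H^s$ diffeomorphisms of $\overline Q$, and let $\DD_\mu$ be the subgroup of those that preserve volume. We recall from \cite{EM,BB} that both are topological groups and smooth Hilbert submanifolds of $H^s(Q;\R^n)$, and that $T_X\DD_\mu=\{w\circ X\colon w\in\HH\}$. The map $(F,X)\mapsto F\circ X$ is continuous from $H^s\times\DD$ to $H^s$, and it is smooth in $X$ if $F\in C^\infty$.

For a positive $\rho\in H^s(Q)$, the weighted Leray projection is
\begin{equation}\label{leray}
P_\rho F=F-\sigma\nabla p,\qquad\text{where }\ \dv(\sigma\nabla p)=\dv F\text{ in }Q,\quad\sigma\p_\nn p=F\cdot\nn\text{ on }\p Q.
\end{equation}
It is bounded on $L^2$, and its kernel consists of the fields $\sigma\nabla\varphi$. Writing the equation as $\Delta p=\rho\dv F-\nabla\log\sigma\cdot\nabla p$ and bootstrapping, we see that $P_\rho$ is bounded from $H^s$ onto $\HH$. In the same way, $H^1_{\rm loc}$ solutions of $\dv(\sigma\nabla p)=0$ belong to $H^{s+1}_{\rm loc}$, with the corresponding interior estimate.

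We cut off divergence-free fields through their potentials. If $u\in L^2(\R^n)$ is divergence-free and supported in a fixed ball, and $\theta\in C_c^\infty(Q)$, we set
\[
(C_\theta u)_i=\p_j\left(\theta\,\Delta^{-1}(\p_ju_i-\p_iu_j)\right).
\]
Then $C_\theta u$ is divergence-free, is supported in $\supp\theta$, and equals $u$ in the interior of $\{\theta=1\}$. By interior regularity,
\begin{equation}\label{cutoff}
\|C_\theta u\|_{H^m}\lesssim\|u\|_{H^m(U)}+\|u\|_{L^2}
\end{equation}
for all $m\geq0$ and every open $U\supset\supp\theta$. This applies to elements of $\HH$, extended by zero. It also applies to any divergence-free field on a ball containing $\overline Q$, once we have cut it off in an outer annulus and corrected its divergence there.

Finally, we recall the estimate of Sylvester and Uhlmann \cite{SU1,SU2}. For $\zeta\in\C^n$ with $\zeta\cdot\zeta=0$ and $|\zeta|\geq1$, there is a convolution operator $G_\zeta$ such that, for every ball $B$, every integer $m\geq0$, and every $h\in H^m$ supported in $B$,
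\begin{equation}\label{faddeev}
(\Delta+2\zeta\cdot\nabla)G_\zeta h=h,\qquad\|G_\zeta h\|_{H^m(B)}\lesssim_{B,m}|\zeta|^{-1}\|h\|_{H^m}.
\end{equation}

\subsection{Normals to a closed set}

Let $\RR$ be a closed subset of a smooth Hilbert manifold. A covector $\lambda$ at $z\in\RR$ is a \emph{normal} to $\RR$ if $\lambda=d\varphi(z)$ for a smooth function $\varphi$, defined near $z$, whose restriction to $\RR$ has a local maximum at $z$. The following is a version of the theorems of Bony \cite{Bo} and Brezis \cite{Br}.

\begin{lemma}[Invariance]\label{L_bony}
Let $Y$ and $Y'$ be smooth vector fields that are annihilated by every normal at every point of $\RR$. Then
\begin{enumerate}
\item[(i)] every integral curve of $Y$ that meets $\RR$ is contained in $\RR$;
\item[(ii)] every normal annihilates $[Y,Y']$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in a chart near $z_0\in\RR$ and let $d$ be the distance to $\RR$. Suppose that a point $y$ close to $z_0$ has a nearest point $z\in\RR$. Then $\langle y-z,\cdot\rangle$ is a normal at $z$, and so $\langle y-z,Y(y)\rangle=\langle y-z,Y(y)-Y(z)\rangle=O(d(y)^2)$. Hence
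\[
d(e^{hY}y)^2\leq|e^{hY}y-z|^2\leq(1+C|h|)\,d(y)^2+Ch^2
\]
for small $h$. The points that have a nearest point in a given closed subset of a Hilbert space are dense \cite{E}. By continuity, the outer inequality therefore holds for all $y$ near $z_0$. Iterating it $N$ times with $h=t/N$, and letting $N\to\infty$, gives $d(e^{tY}z_0)=0$ for small $|t|$. Thus the set of times at which an integral curve lies in $\RR$ is open and closed, which proves (i).

By (i), the curve $e^{-tY'}e^{-tY}e^{tY'}e^{tY}z=z+t^2[Y,Y'](z)+o(t^2)$ lies in $\RR$ if $z\in\RR$. So $\lambda([Y,Y'])\leq0$ for every normal $\lambda$ at $z$. Exchanging $Y$ and $Y'$ gives (ii).
\end{proof}

\section{3D controllability}\label{sec_3d}

In this section we prove Theorem~\ref{T01} for $n=3$. Everything except the last step of Section~\ref{sec_cgo} is valid for $n=2$ as well.

\step{1} It suffices to reach a state with $\rho\equiv1$ in a time less than $T/3$.
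\smallskip

Indeed, suppose that this can be done from $(\rho_0,u_0)$ and from $(\rho_1,-u_1)$. The system \eqref{euler} is invariant under $(\rho,u,p)(t)\mapsto(\rho,-u,p)(T-t)$, so it remains to join two states of density one in the time that is left. For such states gravity is absorbed by the pressure, and we apply the theorem of Coron \cite{C} and Glass \cite{G1} (see also \cite{G2}): \emph{if $\Gamma$ meets every component of $\p\Omega$, then any two smooth divergence-free fields tangent to $\p\Omega\setminus\Gamma$ are joined, in any positive time, by a smooth solution of the homogeneous Euler equations that is tangent to $\p\Omega\setminus\Gamma$.}

\step{2} We solve the forced equations in a closed container.
\smallskip

In Step~3 the container has to move, and so we allow for this from the start. Let $Q$ be a bounded, connected, smooth domain, let $b_0\in C_c^\infty(\R^n;\R^n)$, and let $f(t,x)$ be smooth. For $\alpha\in\R$ we set $b=\alpha(1-t)b_0$, and we let $Q_t$ be the image of $Q$ under the flow of $b$. Consider
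\begin{equation}\label{forced}
\begin{split}
\p_t\rho+u\cdot\nabla\rho&=0,\\
\rho(\p_tu+u\cdot\nabla u)+\nabla p&=\rho g+f,\\
\dv(u-b)&=0\quad\text{ in }Q_t,\\
(u-b)\cdot\nn&=0\quad\text{ on }\p Q_t.
\end{split}
\end{equation}
For $\alpha=0$ this is the usual problem in $Q$, whose local theory is classical \cite{M,BV}. In Section~\ref{sec_lwp} we prove the version that we need.

\begin{lemma}[Local well-posedness]\label{L_lwp}
For positive $\rho_0\in H^s(Q)$ and $z_0\in\HH$, the system \eqref{forced} has a unique maximal $H^s$ solution with data $(\rho_0,\alpha b_0+z_0)$. For each $t_1>0$, the set of $(\rho_0,z_0,g,\alpha)$ for which it exists on $[0,t_1]$ is open, and the flow $X\in C^2([0,t_1];H^s(Q))$ of $u$ depends continuously on these parameters. If the data are smooth, then the solution is smooth as long as it exists. If $z_0$, $g$ and $\alpha$ vanish, then
\begin{equation}\label{taylor}
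X(t)=\id+\tfrac12t^2P_{\rho_0}\left(f(0)/\rho_0\right)+o(t^2)\qquad\text{in }H^s.
\end{equation}
\end{lemma}

We will repeatedly use the following scaling. If $(\rho,u,p)$ solves the first two equations of \eqref{forced} with gravity $\varepsilon^2g$, force $f$, and data $(\rho_0,\varepsilon u_0)$, then
\begin{equation}\label{scaling}
(\rho,\varepsilon^{-1}u,\varepsilon^{-2}p)(t/\varepsilon)
\end{equation}
solves them with gravity $g$, force $\varepsilon^{-2}f(t/\varepsilon)$, and data $(\rho_0,u_0)$. The particle paths are the same.

\step{3} We enclose $\Omega$ in a container.
\smallskip

Let $(\rho_0,u_0)$ be admissible, and let $c$ be the value of $\rho_0$ near $\p\Omega\setminus\Gamma$ (take $c=1$ if $\Gamma=\p\Omega$). Choose a compact set $\Sigma\subset\Gamma$, meeting every component of $\p\Omega$, such that $\rho_0=c$ and $u_0\cdot\nn=0$ near the closure of $\p\Omega\setminus\Sigma$. Let $h\in C_c^\infty(\Gamma)$ be small, nonnegative, and positive on $\Sigma$. Then
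\[
Q_0=\Omega\cup\{x+y\,\nn(x)\colon x\in\p\Omega,\ 0\leq y<h(x)\}
\]
is a smooth domain that contains the compact set $\supp(\rho_0-c)$. We extend $\rho_0$ to a smooth positive function on $\overline{Q_0}$ that equals $c$ near $\p Q_0$. We also extend $u_0$ to a field $b_0\in C_c^\infty(\R^n;\R^n)$.

We now solve \eqref{forced}, starting from $Q_0$, with $f=0$, $\alpha=\varepsilon$, gravity $\varepsilon^2g$, and data $(\rho_0,\varepsilon b_0)$. For $\varepsilon=0$ the fluid stays at rest, and so the solution exists on $[0,1]$ for small $\varepsilon>0$. Near the closure of $\p\Omega\setminus\Sigma$ the field $b_0$ is tangent to $\p\Omega$, so its flow locally preserves $\Omega$ there. The rest of $\overline\Omega$ is contained in a compact subset of $Q_0$. Hence, for small $\varepsilon$, we have $\Omega\subset Q_t$ for $t\in[0,1]$, and $Q_t$ coincides with $\Omega$ near $\p\Omega\setminus\Gamma$. Since $\dv b_0=0$ in $\Omega$, the rescaled solution \eqref{scaling} restricts to a solution of \eqref{euler} on $[0,\varepsilon]$ with data $(\rho_0,u_0)$.

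From now on we take $\alpha=0$ and
\[
Q=Q_1,\qquad\omega=\overline Q\setminus\overline\Omega.
\]
The set $\omega$ is relatively open in $\overline Q$ and, for small $\varepsilon$, meets every component of $\p Q$. Since $b(1)=0$, the state that we have reached has a smooth velocity in $\HH$. Its density is smooth and equals $c$ near $\p Q$.

\step{4} We show that the velocity can be ignored.
\smallskip

A \emph{stage} is a smooth solution of \eqref{forced} in $Q$ whose force is supported in a compact subset of $\omega\cap Q$. A \emph{surgery} instantaneously replaces $\rho$ by a smooth positive function that agrees with $\rho$ on $\overline\Omega$, and leaves $u$ unchanged. A \emph{trajectory} is a finite succession of stages and surgeries. Its flow is obtained by composing the flows of the stages. The restriction of a trajectory to $\Omega$ is a solution of \eqref{euler}.

We say that a smooth density $\rho$ \emph{leads to} a set $\mathcal U$ of densities if, for every smooth $u\in\HH$, every $g\in\R^n$, and every $T>0$, some trajectory of duration less than $T$ starts from $(\rho,u)$ and ends with a density in $\mathcal U$. If $\rho$ leads to $\mathcal U$, and every element of $\mathcal U$ leads to $\mathcal U'$, then $\rho$ leads to $\mathcal U'$. By Steps~1 and~3, we have to show that a density which is constant near $\p Q$ leads to $\{1\}$.

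Lemma~\ref{L_lwp} and \eqref{scaling} give the following \emph{restart principle}. Consider an $H^s$ solution on $[0,t_1]$ with data $(\rho,0)$, no gravity, a smooth force supported as above, and flow $\Phi$. Let $\rho_j$ be smooth, with $\rho_j\to\rho$ in $H^s$. Let $u_j\in\HH$ be arbitrary smooth fields, and let $g$ be arbitrary. If $\varepsilon_j\to0$ so fast that $\varepsilon_ju_j\to0$ in $H^s$, then for large $j$ there is a stage of duration $\varepsilon_jt_1$, starting from $(\rho_j,u_j)$, whose flow $\Phi^j$ satisfies
\begin{equation}\label{restart}
\Phi^j(\varepsilon_jt)\to\Phi(t)\quad\text{ in }H^s,\qquad t\in[0,t_1].
\end{equation}
The same holds if the reference solution is interrupted by finitely many surgeries, each of which is a continuous map on positive $H^s$ densities. The final densities then converge in $H^s$ as well.

\step{5} (The return flows) We divide the fluid into pieces.
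\smallskip

Fix $\chi\in C^\infty(\overline Q;[0,1])$ that is supported in $\omega$ and equals $1$ on a relatively open set $O$ meeting every component of $\p Q$. Let $\mathcal G\subset\DD_\mu$ be the group generated by the flows of smooth fields in $\HH$. The next lemma is a variant of the constructions in \cite{C,G1,KO}, and is proved in Section~\ref{sec_return}.

\begin{lemma}[Return flows]\label{L_return}
There is a stage with $\rho\equiv1$ and $g=0$, defined on an interval $[0,2M]$ with $M\in\mathbb N$ and starting from rest, whose flow $\Phi$ satisfies $\Phi(2m)=\id$ and $\Phi_m:=\Phi(2m-1)\in\mathcal G$ for $m=1,\dots,M$, and
\begin{equation}\label{cover}
\overline Q=\bigcup_{m=1}^M\Phi_m^{-1}(O).
\end{equation}
\end{lemma}

The sets $\Phi_m^{-1}(O)$ are the pieces.

\step{6} (The rearrangement) We make an inhomogeneous fluid imitate the return flows.
\smallskip

This is the main step. It is proved in Sections~\ref{sec_rearr} and~\ref{sec_cgo}.

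\begin{lemma}[Rearrangement]\label{L_rearr}
Let $\rho_0$ be a smooth density that equals a constant $c$ near $\p Q$, let $\Phi\in\mathcal G$, and let $\eta>0$. Then $\rho_0$ leads to the set of smooth densities $\rho$ that equal $c$ near $\p Q$ and satisfy
\[
\|\log\rho-\log\rho_0\circ\Phi^{-1}\|_{H^s}<\eta .
\]
\end{lemma}

\step{7} We eliminate the density variations piece by piece.
\smallskip

We pass through the pieces twice. The first pass makes the variations small, and the second removes them exactly.

\step{7a} If $\rho$ equals $c$ near $\p Q$, then $\rho$ leads to $\{\rho'\colon\|\log(\rho'/c)\|_{H^s}<\delta\}$ for every $\delta>0$.
\smallskip

Write $\ell=\log(\rho/c)$. For $m=1,\dots,M$ in turn, we apply Lemma~\ref{L_rearr} with $\Phi_m$, perform the surgery $\ell\mapsto(1-\chi)\ell$, and apply Lemma~\ref{L_rearr} with $\Phi_m^{-1}$. The density remains equal to $c$ near $\p Q$ throughout. The $m$-th round replaces $\ell$ by $(1-\chi\circ\Phi_m)\ell$, up to an error of size $C\eta$ in $H^s$, where $C$ depends only on $\chi$ and $\Phi_m$. By \eqref{cover}, we have $\prod_m(1-\chi\circ\Phi_m)=0$. Thus $\|\ell\|_{H^s}\leq C'\eta$ after $M$ rounds, with $C'$ independent of $\eta$, and it remains to take $\eta$ small.

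\step{7b} There is $\delta>0$ such that, for every $c>0$, each smooth $\rho$ with $\|\log(\rho/c)\|_{H^s}<\delta$ leads to $\{c\}$.
\smallskip

Multiplying $(\rho,p,f)$ by a constant, we may assume that $c=1$. We interrupt the stage of Lemma~\ref{L_return} at the times $2m-1$ by the surgery $\rho\mapsto\rho^{1-\chi}$, which has no effect on it. If $\delta$ is small, the restart principle gives an arbitrarily short trajectory that starts from $\rho$, with any given velocity and gravity, and has the same surgeries. Its flow maps $X_m$ at the times of the surgeries are as close to $\Phi_m$ as we wish. By \eqref{cover} and compactness, the sets $X_m^{-1}(O)$ still cover $\overline Q$. The final value of $\log\rho$ at the particle that started from $x$ is therefore
\[
\log\rho(x)\prod_{m=1}^M\bigl(1-\chi(X_m(x))\bigr)=0 .
\]

\step{7c} We conclude the proof.
\smallskip

By Steps~7a and~7b, the density obtained in Step~3 leads to $\{c\}$. Since $\delta$ in Step~7b does not depend on the constant, finitely many further applications of that step show that $c$ leads to $\{1\}$. This proves the first claim of Theorem~\ref{T01}.

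For the second claim, suppose that $\rho$ leads to $\{1\}$, and take a trajectory without gravity from $(\rho,0)$ to a state of density one. We regard each of its surgeries as multiplication by a fixed smooth function. By the restart principle, every smooth density close to $\rho$ in $H^s$ leads to $\{\rho'\colon\|\log\rho'\|_{H^s}<\delta\}$, and hence to $\{1\}$. Finally, a smooth perturbation of $\rho_0$ that is small in $H^s(\Omega)$ has a smooth extension that is small in $H^s(Q_0)$. By Lemma~\ref{L_lwp}, it changes the density obtained in Step~3 only slightly in $H^s(Q)$. The same applies to $\rho_1$, and the second claim follows.

\medskip
It remains to prove the three lemmas.

\subsection{Proof of the local well-posedness lemma}\label{sec_lwp}

We follow the method of Ebin and Marsden \cite{EM,M}. Let $\Psi_\tau=e^{\tau b_0}$, so that $Q_t=\Psi_\tau(Q)$ with $\tau=\alpha(t-t^2/2)$. For $\Xi\in\DD$ we set $X=\Psi_\tau\circ\Xi$ and $\rho=\rho_0\circ X^{-1}$, and we define
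\[
\Pi F=\bigl(P_\rho(F\circ X^{-1})\bigr)\circ X,
\]
where $P_\rho$ is the projection \eqref{leray} on $\Psi_\tau(Q)$.

We claim that $\Pi$ is a smooth function of $(\tau,\Xi,\rho_0)$ with values in the bounded operators on $H^s(Q)$. Let $\nabla_X=(\nabla X)^{-T}\nabla$, and define $\dv_X$ and $\curl_X$ accordingly. The coefficients of these operators are smooth functions of $(\tau,\Xi)$ with values in $H^{s-1}$. We have
\begin{equation}\label{Pi}
\Pi F=F-\rho_0^{-1}\nabla_Xq,
\end{equation}
where $q\in H^1(Q)$ has mean zero and satisfies $\int_Q(F-\rho_0^{-1}\nabla_Xq)\cdot\nabla_X\varphi\,\det\nabla X=0$ for all $\varphi\in H^1(Q)$. By the Lax--Milgram lemma, the operator $F\mapsto q$ from $L^2$ to $H^1$ depends smoothly on the parameters. So does $\Pi$, as an operator on $L^2$. Now let
\[
\mathcal BV=\bigl(V,\ \dv_XV,\ \curl_X(\rho_0V),\ V\cdot(\nn\circ X)\bigr)\in L^2\times H^{s-1}\times H^{s-1}\times H^{s-1/2}(\p Q)
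\]
for $V\in H^s$, where $\nn$ is the normal to the smooth domain $\Psi_\tau(Q)$. The operator $\mathcal B$ depends smoothly on the parameters. It is bounded below, by the div-curl estimate \cite{BB}
\[
\|u\|_{H^s}\lesssim\|u\|_{L^2}+\|\dv u\|_{H^{s-1}}+\|\curl u\|_{H^{s-1}}+\|u\cdot\nn\|_{H^{s-1/2}},
\]
since the term $\nabla\rho\times u$ in $\curl(\rho u)$ is absorbed by interpolation. Moreover, $\mathcal B\Pi F=(\Pi F,0,\curl_X(\rho_0F),0)$, so the operator $\mathcal B\Pi$ also depends smoothly on the parameters. The claim follows from $\Pi=(\mathcal B^*\mathcal B)^{-1}\mathcal B^*(\mathcal B\Pi)$.

Let $X$ be the flow of $u$, and set $Z=(u-b)\circ X$. The system \eqref{forced} says that
\[
\dot X=b\circ X+Z,\qquad\Pi Z=Z,\qquad\Pi\bigl(\ddot X-g-\rho_0^{-1}f\circ X\bigr)=0.
\]
Differentiating the constraint $\Pi Z=Z$, we obtain
\begin{equation}\label{ode}
\dot\Xi=\bigl(\nabla\Psi_\tau\circ\Xi\bigr)^{-1}\Pi Z,\qquad\dot Z=\dot\Pi Z+\Pi\Bigl(g+\rho_0^{-1}f\circ X-\frac{d}{dt}(b\circ X)\Bigr).
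\end{equation}
After substituting the first equation into the second, this is a smooth ODE on $\DD\times H^s$, which depends smoothly on $(t,\rho_0,g,\alpha)$. Conversely, since $\Pi\dot\Pi=\dot\Pi(I-\Pi)$, a solution of \eqref{ode} satisfies $\frac{d}{dt}(I-\Pi)Z=-\dot\Pi(I-\Pi)Z$. Thus the constraint propagates, and \eqref{ode} with data $(\id,z_0)$ is equivalent to \eqref{forced}. This gives existence, uniqueness, continuous dependence, and \eqref{taylor}.

For smooth data we can also solve \eqref{ode} in $H^m$ for any $m>s$. The pressure satisfies
\[
\dv(\sigma\nabla p)=\dv(\sigma f)-\p_iu_j\p_ju_i-(\p_t+u\cdot\nabla)\dv b .
\]
If $d(t,x)$ is a smooth defining function of $Q_t$, then $(\p_t+u\cdot\nabla)^2d=0$ on $\p Q_t$. This gives a Neumann condition for $p$ that contains no derivatives of $u$. Hence $\|\nabla p\|_{H^m}\leq C(1+\|(\rho,u)\|_{H^m})$, and the usual commutator estimate gives
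\[
\frac{d}{dt}\|(\rho,u)\|_{H^m}\leq C\bigl(1+\|(\rho,u)\|_{H^m}\bigr).
\]
Here $C$ depends on the solution only through $\|(\rho,u)\|_{H^s}$ and $\inf\rho$. Thus $X$, $\dot X$ and $\ddot X=(g+\sigma f-\sigma\nabla p)\circ X$ stay bounded in $H^m$ on compact subintervals of the lifespan of the $H^s$ solution. The $H^m$ solution of \eqref{ode} can therefore be continued throughout that lifespan. This proves Lemma~\ref{L_lwp}.

\subsection{Construction of the return flows}\label{sec_return}

Here we prove Lemma~\ref{L_return}. Let $\mathcal V=\{P_1F\colon F\in C_c^\infty(\omega\cap Q)\}$. For $x\in\overline Q$, let $S=Q$ if $x\in Q$, and let $S$ be the component of $\p Q$ containing $x$ otherwise. We first show that
\begin{equation}\label{span}
\{w(x)\colon w\in\mathcal V\}=T_xS.
\end{equation}

Let $e\in T_xS$ be orthogonal to the left-hand side, and set $L(F)=e\cdot(P_1F)(x)$ for $F\in C^\infty(\overline Q)$. As a distribution in $Q\setminus\{x\}$, the functional $L$ annihilates gradients and divergence-free test fields, so it is harmonic there. It vanishes in $\omega\cap Q$, and hence in all of $Q\setminus\{x\}$. If $F$ vanishes in a fixed neighbourhood of $x$, then $|L(F)|\lesssim\|F\|_{L^2}$, by local regularity for the Neumann problem. It follows that $L(F)=0$ whenever $F$ vanishes near $x$. Since $P_1$ is bounded on $C^{1/2}(\overline Q)$, a cutoff argument gives $L(F)=0$ whenever $F(x)=0$.

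Now take a smooth function $d$ that vanishes on $\p Q$ and is such that $\nu=\nabla d(x)$ is a unit vector orthogonal to $e$. The field $u=(\nu\cdot\nabla d)e-(e\cdot\nabla d)\nu$ belongs to $\HH$, and $u(x)=e$. Since constant fields are gradients, we get $0=L(u-e)=|e|^2$. This proves \eqref{span}.

By \eqref{span} and the inverse function theorem, the group generated by the flows of fields in $\mathcal V$ has open orbits in the connected manifold $S$. It thus acts transitively on $S$. As $O$ meets $S$, some element of this group maps $x$ into $O$. By compactness, finitely many elements $\Phi_1,\dots,\Phi_M$ satisfy \eqref{cover}.

If $w=P_1F\in\mathcal V$ and $\beta\in C_c^\infty(\R)$, then $\beta(t)w$ solves the homogeneous Euler equations with a force supported in $\supp F$. Indeed, $w-F$ is a gradient, and $w\cdot\nabla w-\frac12\nabla|w|^2$ vanishes where $\curl w=\curl F$ does. We realize $\Phi_m$ on $[2m-2,2m-1]$ by a succession of such solutions, and we run them backwards on $[2m-1,2m]$. This proves Lemma~\ref{L_return}.

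\subsection{Proof of the rearrangement lemma}\label{sec_rearr}

Here we deduce Lemma~\ref{L_rearr} from the following statement, in which $W$ is given by \eqref{def_W}.

\begin{lemma}[Completeness of the brackets]\label{L_cgo}
Let $B\subset\R^n$ be an open ball, and let $\sigma>0$ be such that $\sigma-1\in H^s(\R^n)$ has compact support in $B$. Then $W(p,p')\in H^s_{\rm loc}(B)$ for all solutions $p,p'\in H^1_{\rm loc}(B)$ of $\dv(\sigma\nabla p)=0$. If $v\in H^{-s}(\R^n)$ is divergence-free, has compact support in $B$, and satisfies $\langle v,W(p,p')\rangle=0$ for all such $p,p'$, then $v=0$.
\end{lemma}

We may assume that $c=1$. We fix a smooth $u_0\in\HH$, the gravity $g$, and $T>0$. Let $K=\{x\in Q\colon\dist(x,\p Q)\geq d_0\}$. We take $d_0>0$ so small that $K$ has smooth boundary, $\overline Q\setminus K$ is a disjoint union of collars of the components of $\p Q$, and $\rho_0=1$ outside $K$.

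\step{1} We define the reachable set.
\smallskip

Let $\mathcal S\subset\DD_\mu$ consist of the identity and the final flow maps of all trajectories without surgeries that start from $(\rho_0,u_0)$ and have duration less than $T$. We set
\[
\RR=\{X\in\DD_\mu\colon\text{there exist }X_j\in\mathcal S\text{ with }X_j\to X\text{ in }H^s(K)\}.
\]
This set is closed and contains the identity. Note that no convergence is required outside $K$.

Let $X$ and $X_j$ be as in this definition, and let $\mathcal E$ be an extension operator from $H^s(K)$ to functions supported in a fixed compact subset of $Q$. The maps $\widetilde X_j=X+\mathcal E((X_j-X)|_K)$ belong to $\DD$ for large $j$, agree with $X_j$ on $K$, and converge to $X$ in $H^s(Q)$. Since $\rho_0=1$ outside $K$,
\begin{equation}\label{rhoj}
\rho_0\circ X_j^{-1}=\rho_0\circ\widetilde X_j^{-1}\to\rho_0\circ X^{-1}\qquad\text{in }H^s(Q).
\end{equation}
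The densities on the left equal $1$ near $\p Q$. It therefore suffices to prove that $\mathcal G\subset\RR$. For smooth $w\in\HH$, the vector field $X\mapsto w\circ X$ on $\DD_\mu$ is smooth, and its flow is $X\mapsto e^{tw}\circ X$. By Lemma~\ref{L_bony}(i), it thus suffices to prove that \emph{every normal to $\RR$ is zero}.

Let $\lambda$ be a normal at $X\in\RR$. We set $\rho=\rho_0\circ X^{-1}$ and $D=X(K)$, so that $\rho=1$ outside $D$. We define a bounded functional $v$ on $H^s(Q;\R^n)$ by
\[
\langle v,F\rangle=\lambda\bigl(P_\rho(\sigma F)\circ X\bigr).
\]
Then
\begin{equation}\label{v_prop}
\langle v,\nabla\varphi\rangle=0\quad\text{ for }\varphi\in H^{s+1}(Q),\qquad\langle v,\rho w\rangle=\lambda(w\circ X)\quad\text{ for }w\in\HH .
\end{equation}
In particular, it is enough to show that $v=0$.

\step{2} We show that $v=0$ in $\omega\cap Q$.
\smallskip

Let $f\in C_c^\infty(\omega\cap Q)$ be independent of time. Let $\Phi(t)$ be the flow of the solution with data $(\rho,0)$, force $f$, and no gravity, and fix a small $t>0$. The trajectory that defines $X_j$ ends at a state $(\rho_j,u_j)$, where $\rho_j\to\rho$ by \eqref{rhoj}. We prolong it using the restart principle, with $\varepsilon_j$ so small that the total duration is still less than $T$. Then $\Phi^j(\varepsilon_jt)\circ X_j\in\mathcal S$. On $K$ this map equals $\Phi^j(\varepsilon_jt)\circ\widetilde X_j$, which converges to $\Phi(t)\circ X$ by \eqref{restart}. Together with \eqref{taylor}, this gives
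\[
\RR\ni\Phi(t)\circ X=X+\tfrac12t^2P_\rho(\sigma f)\circ X+o(t^2).
\]
Hence $\langle v,f\rangle\leq0$. Replacing $f$ by $-f$, we get $\langle v,f\rangle=0$.

\step{3} We show that $v$ is supported in $D$.
\smallskip

If $w\in\HH$ is smooth and vanishes near $D$, then $e^{tw}\circ X$ agrees with $X$ on $K$, and so it lies in $\RR$ for all $t\in\R$. Hence
\begin{equation}\label{relabel}
\lambda(w\circ X)=0\qquad\text{for every smooth }w\in\HH\text{ that vanishes near }D.
\end{equation}
By \eqref{v_prop} and \eqref{relabel}, the distribution $v$ is divergence-free and curl-free in $Q\setminus D$, and so it is harmonic there. Each component of $Q\setminus D$ is a one-sided neighbourhood of a component of $\p Q$, and thus meets $\omega\cap Q$. By Step~2 and analyticity, $v=0$ in $Q\setminus D$.

We still have to exclude a contribution from $\p Q$. Let $U\subset Q$ be an open neighbourhood of $D$, and let $\theta\in C_c^\infty(U)$ equal $1$ near $D$. By \eqref{relabel}, we have $\lambda(w\circ X)=\lambda((C_\theta w)\circ X)$ for smooth $w\in\HH$, and by density for all $w\in\HH$. Suppose that $F$ vanishes on $U$, and let $w=P_\rho(\sigma F)$. In $U$ we have $w=-\sigma\nabla p$ with $\dv(\sigma\nabla p)=0$. Interior regularity and \eqref{cutoff} then give
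\[
|\langle v,F\rangle|\lesssim\|C_\theta w\|_{H^s}\lesssim\|w\|_{L^2}\lesssim\|F\|_{L^2}.
\]
Approximating in $L^2$ by test fields, we conclude that $\langle v,F\rangle=0$ for every $F\in H^s(Q)$ that vanishes near $D$. Thus $v$ is a divergence-free element of $H^{-s}(\R^n)$ supported in $D$.

\step{4} We compute the brackets.
\smallskip

For $F\in H^s(Q)$ vanishing near $K$, let $Y_F$ be the vector field on $\DD_\mu$ given by $Y_F(X')=\Pi(X')F$. Here $\Pi(X')$ is the projection of Section~\ref{sec_lwp} with $\tau=0$ and $\Xi=X'$, so $Y_F$ is smooth. By Step~3, we have $\lambda(Y_F(X))=\langle v,\rho\,F\circ X^{-1}\rangle=0$. Steps~2 and~3 apply to every normal at every point of $\RR$. Hence Lemma~\ref{L_bony}(ii) gives
\begin{equation}\label{bracket_zero}
\lambda([Y_F,Y_{F'}])=0
\end{equation}
for all $F,F'$ that vanish near $K$.

We extend $\sigma$ by $1$ outside $Q$. Let $B$ be an open ball containing $\overline Q$, let $p$ be a real solution of $\dv(\sigma\nabla p)=0$ in $B$, and set
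\[
u=C_\theta(\sigma\nabla p)\in\HH,\qquad F=\bigl(\rho u-\nabla(\theta p)\bigr)\circ X .
\]
Then $F\in H^s$ vanishes near $K$. Since $\sigma=1$ on the support of $F\circ X^{-1}$, we have $F\circ X^{-1}=u-\sigma\nabla(\theta p)$, and so $Y_F(X)=u\circ X$. We define $u'$ and $F'$ from a second solution $p'$ in the same way, and write $Y=Y_F$ and $Y'=Y_{F'}$.

On a fixed neighbourhood of $K$, formula \eqref{Pi} gives the identities
\[
\rho_0\,Y_j(X')\nabla X'_j=-\nabla q(X'),\qquad\rho_0\,Y'_j(X')\nabla X'_j=-\nabla q'(X')
\]
for all $X'\in\DD_\mu$, where $q,q'\in H^1$ depend smoothly on $X'$. We differentiate the second identity along $Y$ and the first along $Y'$, and subtract. At $X'=X$ this yields
\[
\rho_0\,[Y,Y']_j\nabla X_j=\rho_0\bigl(Y_j\nabla Y'_j-Y'_j\nabla Y_j\bigr)+\nabla\widetilde\pi\qquad\text{near }K,
\]
for some $\widetilde\pi\in H^1$. We write $[Y,Y'](X)=z\circ X$, with $z\in\HH$, and $\widetilde\pi=\pi\circ X$. Then, near $D$,
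\[
\rho z=\rho\bigl(u_j\nabla u'_j-u'_j\nabla u_j\bigr)+\nabla\pi=W(p,p')+\nabla\pi .
\]
In the last equality we used $u=\sigma\nabla p$ and $u'=\sigma\nabla p'$; the two terms that contain $\nabla\sigma$ cancel. Since $\rho z$ and $W(p,p')$ are in $H^s$ near $D$, the function $\pi$ is in $H^{s+1}$ there. By \eqref{bracket_zero}, \eqref{v_prop} and Step~3,
\[
0=\lambda(z\circ X)=\langle v,\rho z\rangle=\langle v,W(p,p')\rangle .
\]
This extends to complex solutions by bilinearity. Lemma~\ref{L_cgo} now gives $v=0$, which proves Lemma~\ref{L_rearr}.

\subsection{Completeness of the brackets}\label{sec_cgo}

Here we prove Lemma~\ref{L_cgo}. Norms of functions that are not compactly supported are taken on fixed balls containing $\overline B$, which may shrink from line to line.

\step{1} We record two formulas for $W$.
\smallskip

Since $p$ and $p'$ are solutions, we have $W_i=\p_j\bigl(\sigma(\p_jp\,\p_ip'-\p_jp'\,\p_ip)\bigr)$. Equivalently,
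\begin{equation}\label{W1}
2W=\cA N,\qquad\text{where }\ N=p\nabla p'-p'\nabla p\ \text{ and }\ (\cA N)_i=\p_j\bigl(\sigma(\p_jN_i-\p_iN_j)\bigr).
\end{equation}
The operator $\cA$ is formally symmetric, and $\dv\cA N=0$ for every $N$. In particular $\dv W=0$. On the other hand, in terms of $a=\sigma^{1/2}\nabla p$ and $a'=\sigma^{1/2}\nabla p'$, which are in $H^s_{\rm loc}$,
\begin{equation}\label{W2}
W=a_j\nabla a'_j-a'_j\nabla a_j,\qquad\p_iW_l-\p_lW_i=2\bigl(\p_ia_j\,\p_la'_j-\p_la_j\,\p_ia'_j\bigr).
\end{equation}
Thus $W$, $\dv W$ and $\curl W$ are in $H^{s-1}_{\rm loc}$, and so $W\in H^s_{\rm loc}$.

\step{2} We construct exponential solutions.
\smallskip

Let $\kappa=\sigma^{-1/2}\Delta\sigma^{1/2}$, which is a compactly supported element of $H^{s-2}$. If $\zeta\cdot\zeta=0$ and $|\zeta|$ is large, then by \eqref{faddeev} the equation $r=G_\zeta(\kappa(1+r))$ has a solution with
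\begin{equation}\label{r_est}
\|r\|_{H^{s-2}}\lesssim|\zeta|^{-1}.
\end{equation}
The function $p=e^{\zeta\cdot x}\phi$, where $\phi=\sigma^{-1/2}(1+r)$, solves $\dv(\sigma\nabla p)=0$ in $\R^n$.

We also need a rough bound at the top order. Since
\[
\Delta\phi=-2\zeta\cdot\nabla\phi-\nabla\log\sigma\cdot(\nabla\phi+\zeta\phi),
\]
interior regularity gives $\|\phi\|_{H^{m+1}}\lesssim|\zeta|\,\|\phi\|_{H^m}$ for $s-2\leq m\leq s$. Hence
\begin{equation}\label{a_est}
\|e^{-\zeta\cdot x}a\|_{H^s}\lesssim|\zeta|^3,\qquad\|e^{-\zeta\cdot x}\nabla a\|_{H^{s-1}}\lesssim|\zeta|^4 .
\end{equation}

Let $p'$ and $r'$ correspond to a second vector $\zeta'$, with $|\zeta'|=|\zeta|$ and $\zeta+\zeta'=-ik$, where $k\in\R^n$. Then $N=\sigma^{-1}e^{-ik\cdot x}J$, with
\[
J=(\zeta'-\zeta)(1+r)(1+r')+(1+r)\nabla r'-(1+r')\nabla r,
\]
and \eqref{r_est} gives
\begin{equation}\label{J_est}
\|J-(\zeta'-\zeta)\|_{H^{s-3}}\lesssim1 .
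\end{equation}

\step{3} We show that $v\in C^5$.
\smallskip

Let $|k|$ be large, let $e$ be a real unit vector orthogonal to $k$, and take
\[
\zeta=\tfrac12(-ik-|k|e),\qquad\zeta'=\tfrac12(-ik+|k|e).
\]
We estimate $w=e^{ik\cdot x}W$ in two ways. First, we use \eqref{W1} and \eqref{J_est}. The terms in which both derivatives fall on $e^{-ik\cdot x}$ contribute $-|k|^2J+(k\cdot J)k$ to $2w$, and the remaining terms are $O(|k|^2)$ in $H^{s-5}$. Since $\zeta'-\zeta=|k|e$, we get
\[
\|2w+|k|^3e\|_{H^{s-5}}\lesssim|k|^2.
\]
Second, \eqref{W2} and \eqref{a_est} show that $w$, $\dv w$ and $\curl w$ are $O(|k|^8)$ in $H^{s-1}$. Hence $\|w\|_{H^s}\lesssim|k|^8$.

Let $R$ be the product of $e+2|k|^{-3}w$ with a fixed function in $C_c^\infty(B)$ that equals $1$ near $\supp v$. Then
\begin{equation}\label{R_est}
\|R\|_{H^{s-5}}\lesssim|k|^{-1},\qquad\|R\|_{H^s}\lesssim|k|^5,
\end{equation}
and the hypothesis $\langle v,W\rangle=0$ becomes
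\[
\widehat v(k)\cdot e=\langle v,e^{-ik\cdot x}R\rangle=(2\pi)^{-n}\int\widehat v(k-\xi)\cdot\widehat R(\xi)\,d\xi .
\]
Since $k\cdot\widehat v(k)=0$, we can choose $e$ so that $|\widehat v(k)|\lesssim|\widehat v(k)\cdot e|$. We split the integral at $|\xi|=|k|/2$. On the inner part we use $\|\widehat R\|_{L^1}\lesssim\|R\|_{H^2}\lesssim|k|^{-1}$. On the outer part we use $|k-\xi|\leq3|\xi|$. If $v\in H^{-m}$ with $0\leq m\leq s$, this gives
\begin{equation}\label{bootstrap}
|\widehat v(k)|\lesssim|k|^{-1}\sup_{|k'-k|\leq|k|/2}|\widehat v(k')|+\|v\|_{H^{-m}}\Bigl(\int_{|\xi|>|k|/2}|\xi|^{2m}|\widehat R(\xi)|^2\,d\xi\Bigr)^{1/2}.
\end{equation}

Since $v$ has compact support, we know at the outset that $|\widehat v(k)|\lesssim(1+|k|)^s$. For $m=s$, the last term in \eqref{bootstrap} is $O(|k|^5)$, by \eqref{R_est}. Each use of \eqref{bootstrap} therefore lowers the exponent by one, until we reach $|\widehat v(k)|\lesssim(1+|k|)^5$. In particular $v\in H^{-7}$. We now take $m=7$. Since $s-5=15$, the first bound in \eqref{R_est} shows that the last term in \eqref{bootstrap} is $O(|k|^{-9})$. Iterating again, we obtain $|\widehat v(k)|\lesssim(1+|k|)^{-9}$, and so $v\in C^5$.

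\step{4} We show that $v=0$ if $n=3$.
\smallskip

The argument is the one used for magnetic potentials by Sun \cite{S}. By Step~3 and \eqref{W1}, we have $\int\cA v\cdot N=0$. Fix $k\neq0$, and let $e_1,e_2$ be orthonormal and orthogonal to $k$. For large $\tau>0$, we set $\tau'=(\tau^2+|k|^2/4)^{1/2}$ and
\[
\zeta=-\tfrac i2k-\tau'e_1-i\tau e_2,\qquad\zeta'=-\tfrac i2k+\tau'e_1+i\tau e_2 .
\]
By \eqref{J_est}, $J/(2\tau)\to e_1+ie_2$ uniformly on $B$ as $\tau\to\infty$. Hence the compactly supported field $A=\sigma^{-1}\cA v$ satisfies $\widehat A(k)\cdot(e_1+ie_2)=0$. The same holds with $-e_2$ in place of $e_2$, so $\widehat A(k)$ is parallel to $k$. Thus $A=\nabla\varphi$ for some $\varphi$. Since $\cA v$ is divergence-free and compactly supported,
\[
\int\sigma|A|^2=\int\cA v\cdot\nabla\overline\varphi=0.
\]
Therefore $\cA v=0$, and $\int\sigma|\curl v|^2=-\int\cA v\cdot\overline v=0$. So $v$ is harmonic and compactly supported, which means that $v=0$. This proves Lemma~\ref{L_cgo}, and hence Theorem~\ref{T01}, for $n=3$.

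\section{2D controllability}\label{sec_2d}

For $n=2$, only Step~4 of Section~\ref{sec_cgo} has to be replaced, because $|\zeta|$ cannot tend to infinity while $k$ is fixed. We use instead the first-order system of Brown and Uhlmann \cite{BU} and the quadratic phases of Bukhgeim \cite{Bu}, in the spirit of \cite{GT}.

We identify $\R^2$ with $\C$, and write $\p=\p_z$ and $\bar\p=\p_{\bar z}$. Let $\gamma=\p_1v_2-\p_2v_1$, which is in $C_c^4(B)$ by Step~3 of Section~\ref{sec_cgo}. It suffices to show that $\gamma=0$, since $v$ is then harmonic and compactly supported.

Let $\mu=-\frac12\p\log\sigma$, and suppose that $w_1,w_2\in H^1(B)$ satisfy
\begin{equation}\label{dirac}
\bar\p w_1=\mu w_2,\qquad\p w_2=\overline\mu w_1 .
\end{equation}
Then $\bar\p(\sigma^{-1/2}w_1)=\p(\sigma^{-1/2}w_2)$, so that $(w_1,w_2)=\sigma^{1/2}(\p p,\bar\p p)$ for some $p$. Moreover, $\bar\p(\sigma^{1/2}w_1)+\p(\sigma^{1/2}w_2)=0$, which says that $\dv(\sigma\nabla p)=0$. Integrating by parts in \eqref{W1} gives
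\[
\int v\cdot W(p,p')=-\int\sigma\gamma\,(\p_1p\,\p_2p'-\p_2p\,\p_1p').
\]
The hypothesis of Lemma~\ref{L_cgo} therefore implies that
\begin{equation}\label{orth2d}
\int\gamma\,(w_1w_2'-w_2w_1')=0
\end{equation}
for any two solutions of \eqref{dirac}.

\step{1} We estimate an oscillatory integral.
\smallskip

Fix $z_0\in B$, and set $\Theta=(z-z_0)^2$ and $E=e^{\tau(\Theta-\overline\Theta)}$, where $\tau\in\R$ and $|\tau|$ is large. Then $|E|=1$, and the Fourier transform of $E$ has modulus $\pi/(2|\tau|)$. Let $\theta$ be a test function equal to $1$ on $B$. The functional $h\mapsto\int E\theta h$ has norm $O(1)$ on $L^2$, and norm $O(|\tau|^{-1})$ on $H^{9/8}$. By interpolation, it has norm $O(|\tau|^{-2/3})$ on $H^{3/4}$. In the plane, multiplication is bounded from $H^1\times H^1$ to $H^{3/4}$, and so
\begin{equation}\label{osc}
\Bigl|\int Eh_1h_2\Bigr|\lesssim|\tau|^{-2/3}\|h_1\|_{H^1(B)}\|h_2\|_{H^1(B)}\qquad\text{if }\supp h_1\subset B .
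\end{equation}

\step{2} We construct solutions with quadratic phase.
\smallskip

The pair $(w_1,w_2)=\bigl(e^{\tau\Theta}(1+r_1),\,e^{\tau\overline\Theta}r_2\bigr)$ solves \eqref{dirac} if
\[
r_2=\p^{-1}\bigl(\overline\mu E(1+r_1)\bigr),\qquad r_1=\bar\p^{-1}\bigl(\mu\overline Er_2\bigr),
\]
where $\p^{-1}$ and $\bar\p^{-1}$ are the Cauchy transforms. On functions supported in $B$, these transforms are bounded from $L^2$ to $H^1_{\rm loc}$, and from $H^{-1}(\R^2)$ to $L^2(B)$. By \eqref{osc}, the map $h\mapsto\overline\mu Eh$ has norm $O(|\tau|^{-2/3})$ from $H^1(B)$ to $H^{-1}(\R^2)$. A Neumann series thus gives a solution $r_1,r_2\in H^1(B)$ with
\begin{equation}\label{r2d}
\|r_1\|_{H^1(B)}+\|r_2\|_{L^2(B)}\lesssim|\tau|^{-2/3}.
\end{equation}
The system \eqref{dirac} is invariant under $(w_1,w_2)\mapsto(\overline{w_2},\overline{w_1})$. Applying this to the solution with parameter $-\tau$, we obtain a second solution $(w_1',w_2')=\bigl(e^{-\tau\Theta}r_2',\,e^{-\tau\overline\Theta}(1+r_1')\bigr)$, where $r_1'$ and $r_2'$ also satisfy \eqref{r2d}.

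\step{3} We let $\tau\to+\infty$.
\smallskip

Inserting these two solutions into \eqref{orth2d}, and using \eqref{osc} and \eqref{r2d}, we find that
\[
\int E\gamma=-\int E\gamma\,(r_1+r_1'+r_1r_1')+\int\overline E\gamma\,r_2r_2'=O(\tau^{-4/3}).
\]
By stationary phase, $\tau\int E\gamma\to\frac\pi2\gamma(z_0)$. Hence $\gamma(z_0)=0$ for every $z_0\in B$. This proves Lemma~\ref{L_cgo} for $n=2$, and completes the proof of Theorem~\ref{T01}.

\end{document}
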